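\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\def\Z{{\mathbf Z}}
\def\N{{\mathbf N}}
\def\F{{\mathbf F}}
\def\J{{\mathbf J}}
\def\eps{\varepsilon}
\newcommand{\statement}[2]{\par\vspace{3mm}\noindent{\bfseries #1.} {\itshape #2}\par\vspace{3mm}}
\newcommand{\topic}[1]{\par\vspace{3mm}\noindent{\bfseries #1.}}

\title{Bernoulli joinings and non-Bernoulli K-actions of countable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We answer the question whether every infinite amenable group has a
non-Bernoulli action of completely positive entropy. Such actions were known
for groups with an element of infinite order. It is proved that every
countably infinite group has a continuum of free uniformly mixing actions,
none of which is a factor of a Bernoulli action or of another member of the
family. For sofic groups these actions have completely positive entropy, and
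for amenable groups the value of the entropy can be prescribed. The actions
are distinguished by means of a Bernoulli joining, the tensor power of a
one-coordinate Markov operator. The same construction disproves Pinsker's
splitting conjecture for every countably infinite amenable group.
\end{abstract}

\section{Introduction}

There are two classical ways to say that a measure-preserving action of a
countable group $G$ is completely random. A \emph{Bernoulli action} is the
shift on a family of independent identically distributed variables indexed by
$G$. A \emph{K-action}, or an action of completely positive entropy, is one
whose nontrivial factors all have positive entropy. Entropy is understood in
the sense of Kolmogorov and Sinai when $G$ is amenable, and as sofic entropy
when $G$ is sofic (see the survey \cite{Bow}). Bernoulli actions are
K-actions; for sofic groups this is a theorem of D.~Kerr \cite{Ke2}.

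For $G=\Z$ the converse was disproved by D.~Ornstein \cite{O1}. Ornstein and
P.~Shields found uncountably many K-automorphisms of the same entropy
\cite{OS}, and S.~Kalikow showed that the $T,T^{-1}$ transformation is not
Bernoulli \cite{Ka}. When the theory of Bernoulli actions \cite{OW} and the
theory of K-actions \cite{RW}, \cite{GTW} had been extended to amenable
groups, the question arose whether the two classes differ for every infinite
amenable group. A.~Dooley, V.~Golodets, D.~Rudolph and S.~Sinel'shchikov
\cite{DGRS} constructed uncountably many non-Bernoulli K-actions of any given
entropy for amenable groups with an element of infinite order. T.~Austin and
P.~Burton \cite{AB} obtained uncountably many K-actions that are not factors
of Bernoulli actions for sofic groups with an element of infinite order. Both
papers co-induce an automorphism from a subgroup isomorphic to $\Z$. This
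gives nothing for periodic groups, and to our knowledge the question has
remained open for them. We remove the restriction in both results, by a
construction that uses only the infinitude of the group.

The proof rests on an idea that V.V.~Ryzhikov and J.-P.~Thouvenot \cite{RT}
used to show that all Bernoulli actions of a countably infinite group are
quasi-similar. A Markov operator $J$ acting on one coordinate defines a
joining $\J=\bigotimes J$ of Bernoulli actions. A property of $J$ that is
preserved by tensor products then passes to $\J$, whatever the structure of
the group. In \cite{RT} this property is injectivity. For us it is
hypercontractivity \cite{Bo}: an event of very small probability almost never
occurs on both sides of the joining. We construct random fields in which such
events survive every invariant perturbation of small density. At the same
time any $m$ coordinates of these fields are exactly independent of all
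coordinates outside a neighbourhood whose size depends only on $m$.

M.S.~Pinsker conjectured that an ergodic automorphism is the direct product of
a K-automorphism and an automorphism of zero entropy. Ornstein found a
counterexample \cite{O2}. In the last section a variant of our construction
gives a counterexample for every countably infinite amenable group.

Several ingredients are borrowed. Nested blocks that can be recognized in
spite of errors go back to \cite{O1}, \cite{OS}, and the connection between
the Bernoulli property and the expansion of small sets is the subject of
\cite{MS}. Partial resampling of independent variables served as an
obstruction to being a Bernoulli factor in \cite{GaS}. From computer science
we take Shamir's secret sharing \cite{Sh}, list decoding of Reed--Solomon
codes with the Johnson bound (see \cite{GuS}), and the choice of a
representative by the least random label \cite{Br}.

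\section{Actions that are not Bernoulli factors}

Let $G$ be a countably infinite group with identity $e$. A \emph{field} is a
family of random variables $X=(X_v)_{v\in G}$, and $X_W$ is its restriction to
$W\subset G$. The group acts by the shifts $(gX)_v=X_{g^{-1}v}$.

\statement{Theorem 2.1}{There is a family of free actions $T_I$ of $G$,
indexed by the sets $I\subset\N$, each of which is the shift on an invariant
finite-valued field $X$, with the following properties.

{\rm (i)} For every $m$ there is a finite set $K\subset G$ such that $X_W$ and
$X_{G\setminus WK}$ are independent whenever $|W|\le m$.

{\rm (ii)} If $I\setminus I'$ is infinite, then $T_I$ is not a factor of
$T_{I'}\times B$ for any Bernoulli action $B$. In particular, for infinite $I$
the action $T_I$ is not a factor of a Bernoulli action.}

Proof. We first describe the plan. Every point of $G$ chooses a parent, the
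parent chooses a parent of the next level, and so on. A parent passes its
symbol to its children through the values of a random polynomial. A few
children together know nothing about this symbol, which gives (i). On the
other hand, a small proportion of all the children determines the polynomial
up to a short list. Hence the polynomial of a remote ancestor can be read even
after a perturbation of the field. For a perturbation by a Bernoulli joining
this is impossible if the polynomial takes too many values, which gives (ii).

\topic{Parameters} Let $q=2^k$, where $k$ is a large multiple of $16$. Here
``large'' means that the numerical inequalities below hold; this requirement
does not involve $G$ or $I$. For $n\ge1$ put
$$q_n=q^{32^{n-1}},\qquad k_n=\log_2q_n,\qquad
t_n=\begin{cases}q_n^{1/4},&n\in I,\\ q_n^{1/8},&n\notin I.\end{cases}$$
Let $\F_n$ be the Galois field with $q_n$ elements, linearly ordered in some
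way. Choose distinct elements $g_n(p)\in G$, $p\in\F_n$, and let $D_n$ be the
set they form. Put
$$E_0=\{e\},\qquad E_n=D_1D_2\cdots D_n,\qquad R_n=E_0\cup\dots\cup E_n.$$
Since $|E_n|\le q_1\cdots q_n$, we have
\begin{equation}\label{sizes}
|E_n|\le q_n^{32/31},\qquad |E_{n-1}|\le q_n^{1/31},\qquad t_{n+1}\ge q_n^4.
\end{equation}
The alphabet of level $n\ge0$ is $A_n=\F_{n+1}\times\F_{n+1}$. For $n\ge1$ it
has $q_n^{64}$ elements, and we identify it, by a fixed bijection, with the
set of polynomials over $\F_n$ of degree less than $64$.

\topic{Parents} The \emph{labels} $\lambda^n_u$ are uniformly distributed in
$\{0,\dots,q_n-1\}$. The \emph{masks} $c^n_u$ are uniformly distributed
polynomials over $\F_n$ of degree less than $t_n$. All these variables, for
$n\ge1$ and $u\in G$, are independent.

The \emph{pointer} $p^n_v$ is the element $p\in\F_n$ for which the pair
$(\lambda^n_{vg_n(p)},p)$ is lexicographically least. The point
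$$\pi_n(v)=v\,g_n(p^n_v)$$
is the \emph{parent} of $v$ at level $n$, and $v$ is its \emph{child}.
Different children of one parent have different pointers. The ancestors of $v$
are $a_0(v)=v$ and $a_n(v)=\pi_n(a_{n-1}(v))\in vE_n$.

Parents are rare:
\begin{equation}\label{rare}
\Pr\bigl(e\in\pi_n(G)\bigr)\le 3q_n^{-15/16}.
\end{equation}
Indeed, put $j=q_n^{1/16}$. The probability that $\lambda^n_e<j$ is
$q_n^{-15/16}$. If $\lambda^n_e\ge j$ and $\pi_n(v)=e$, then $v\in D_n^{-1}$
and all labels in $vD_n$ are at least $j$. The probability that such a $v$
exists is at most $q_n(1-j/q_n)^{q_n}\le q_n\exp(-j)\le q_n^{-15/16}$. Thus
(\ref{rare}) holds even with the constant $2$.

\topic{The field $X$} We want fields $X^n$ with values in $A_n$, $n\ge0$,
connected by the relations
\begin{equation}\label{code}
f^n_u(z)=c^n_u(z)+z^{t_n}X^n_u(z),\qquad
s^n_v=f^n_{\pi_n(v)}(p^n_v),\qquad X^{n-1}_v=(p^n_v,s^n_v).
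\end{equation}
We call $s^n_v$ the \emph{share} of $v$, and $X^n_u$ the \emph{upper part} of
the polynomial $f^n_u$.

Fix $m$, take constant fields for $X^m,X^{m+1},\dots$, and define
$X^{m-1},\dots,X^0$ by (\ref{code}). Let $m\to\infty$ and take a weak limit
point of the joint distributions of all the fields $\lambda^n,c^n,X^n$. The
limit is $G$-invariant. It satisfies (\ref{code}), because each relation
involves finitely many finite-valued variables. The following property also
passes to the limit: for every $n$,
\begin{equation}\label{indep}
\lambda^1,\ c^1,\ \dots,\ \lambda^n,\ c^n,\
(X^n,\lambda^{n+1},\lambda^{n+2},\dots)\quad\text{are independent.}
\end{equation}
We put $X=X^0$ and let $T_I$ be the shift on this field.

\statement{Lemma 2.2}{Let $W\subset G$ and $|W|\le t_n$. Give arbitrary fixed
values to the labels and to $X^n$, and leave the masks $c^1,\dots,c^n$ random.

{\rm (a)} The shares $s^n_v$, $v\in W$, are independent and uniformly
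distributed.

{\rm (b)} The restriction $X_W$ is a function of the restrictions of
$\lambda^1,c^1,\dots,\lambda^n,c^n,X^n$ to $WR_n$. Its distribution does not
depend on the value given to $X^n$.}

Proof. The children of a point $u$ that lie in $W$ have distinct pointers, at
most $t_n$ in number. By interpolation, the values of $c^n_u$ at these
pointers are independent and uniform. Different parents have independent
masks, and adding fixed quantities preserves the uniform distribution. This
proves (a).

The first assertion of (b) follows from $a_{i-1}(v)D_i\subset vE_i$. To prove
the second, fix $c^1,\dots,c^{n-1}$ as well. Then $X_W$ is a fixed function of
the shares $s^n_w$, $w\in a_{n-1}(W)$. This set has at most $t_n$ points, so
(a) applies. The lemma is proved.

\vspace{3mm}
Property (i) now follows. Let $|W|\le m\le t_n$. By (\ref{indep}) and
Lemma 2.2(b), $X_W$ is independent of the collection formed by $X^n$ and the
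variables $\lambda^i_u,c^i_u$ with $i\le n$, $u\notin WR_n$. This collection
determines $X_v$ for all $v\notin WR_nR_n^{-1}$. So we may take
$K=R_nR_n^{-1}$.

The action is free. If $g\ne e$, each event $\{X_v=X_{g^{-1}v}\}$ has
probability at most $1/q$ by Lemma 2.2(a). By (i) there are infinitely many
independent events among them, whence $\Pr(gX=X)=0$.

\topic{Reading the polynomials of the ancestors} To an arbitrary configuration
$y\in A_0^G$ we assign lists of symbols $L^n_u(y)\subset A_n$ and lists of
polynomials $M^n_u(y)$. Start with $L^0_u(y)=\{y_u\}$. For $n\ge1$ put
$$\Gamma^n_u(y)=\bigl\{(p,s)\in\F_n\times\F_n:\
(p,s)\in L^{n-1}_{ug_n(p)^{-1}}(y)\bigr\}.$$
The list $M^n_u(y)$ consists of the polynomials over $\F_n$ of degree less
than $t_n+64$ whose graphs contain at least $q_n^{3/4}$ points of
$\Gamma^n_u(y)$. The list $L^n_u(y)$ consists of their upper parts. These
definitions commute with the shifts, and $M^n_u(y)$ depends only on the
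restriction of $y$ to $uE_n^{-1}$.

\statement{Lemma 2.3}{For all $y$, $u$ and $n\ge1$ we have
$|M^n_u(y)|\le q_n$. If an $A_0$-valued field $Y$ has a $G$-invariant joint
distribution with all the fields $\lambda^i,c^i,X^i$, then for every $n\ge1$
$$\Pr\bigl(f^n_{a_n(e)}\notin M^n_{a_n(e)}(Y)\bigr)\le
\Pr(Y_e\ne X_e)+\frac1{10}.$$}

Proof. By induction the lists $L^{n-1}_v$ have at most $q_n^{1/32}$ elements,
so $|\Gamma^n_u|\le q_n^{33/32}$. The graphs of two different polynomials from
$M^n_u$ have fewer than $t_n+64\le2q_n^{1/4}$ common points. If $M^n_u$
contained $r=q_n^{3/8}$ polynomials, their graphs would cover at least
$$rq_n^{3/4}-\frac{r^2}2\cdot2q_n^{1/4}=q_n^{9/8}-q_n>q_n^{33/32}$$
points of $\Gamma^n_u$. This proves the first assertion.

Call $u$ \emph{$0$-good} if $Y_u=X_u$, and \emph{$i$-good}, for $i\ge1$, if
$f^i_u\in M^i_u(Y)$. If $u$ is $i$-good, then $X^i_u\in L^i_u(Y)$. So an
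$(i-1)$-good child $w$ of $u$ at level $i$ supplies the point
$X^{i-1}_w=(p^i_w,f^i_u(p^i_w))$ of $\Gamma^i_u(Y)$, and different children
supply different points. Consequently a point that is not $i$-good has fewer
than $q_i^{3/4}$ children at level $i$ that are $(i-1)$-good.

Say that $v$ is \emph{lost at level $i$} if $a_{i-1}(v)$ is $(i-1)$-good and
$a_i(v)$ is not $i$-good. The fibres of $a_{i-1}$ have at most $|E_{i-1}|$
points. Hence at most $q_i^{3/4}|E_{i-1}|$ points $v$ with $a_i(v)=e$ are lost
at level $i$, and there are none unless $e\in\pi_i(G)$. Invariance,
(\ref{sizes}) and (\ref{rare}) give
\begin{align*}
\Pr(e\text{ is lost at level }i)
&=\sum_{u\in G}\Pr\bigl(e\text{ is lost at level }i,\ a_i(e)=u\bigr)\\
&=\sum_{v\in G}\Pr\bigl(v\text{ is lost at level }i,\ a_i(v)=e\bigr)\\
&\le 3q_i^{-15/16}\,q_i^{3/4}\,q_i^{1/31}\le q_i^{-1/8}.
\end{align*}
If $a_n(e)$ is not $n$-good, then either $Y_e\ne X_e$ or $e$ is lost at some
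level. Since $\sum_iq_i^{-1/8}\le1/10$, the lemma is proved.

\topic{The Bernoulli joining} For $0<\delta<1/2$ consider the Markov operator
$$J=\begin{pmatrix}1-\delta&\delta\\ \delta&1-\delta\end{pmatrix}$$
on the two-point space with the uniform measure. Its tensor power
$\J=\bigotimes J$ defines a joining $(\omega,\omega')$ of two families of
independent fair bits: $\omega'$ is obtained by flipping each bit of $\omega$
independently with probability $\delta$. Bonami's hypercontractive inequality
(\cite{Bo}; see also \cite[Chapter 9]{OD}) states that
$\|\J^{1/2}\varphi\|_2\le\|\varphi\|_{2-2\delta}$, whatever the number of
bits. For the indicator of a set $C$ it gives
\begin{equation}\label{hyper}
\Pr(\omega\in C,\ \omega'\in C)=\|\J^{1/2}1_C\|_2^2
\le\Pr(\omega\in C)^{1/(1-\delta)}\le\Pr(\omega\in C)^{1+\delta}.
\end{equation}

\topic{Proof of property (ii)} Every Bernoulli action is a factor of the shift
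on a field $\beta$ of independent uniform elements of $\{0,1\}^\N$, so we may
take this shift for $B$. From now on the symbols $X$, $X^n$, $\lambda^n$,
$c^n$, $s^n$, $a_n$, $t_n$ refer to $T_{I'}$, while the lists are formed with
the parameters of $T_I$.

Suppose that $T_I$ is a factor of $T_{I'}\times B$. Then some equivariant
function $Z$ of $(X,\beta)$ is distributed as the field of $T_I$. Choose a
finite set $W$, a number $b$, and an $A_0$-valued function $Y_e$ of $X_W$ and
of $b$ bits of $\beta$, such that
$$\Pr(Y_e\ne Z_e)\le\frac1{10}.$$
The shifts of $Y_e$ form a field $Y$. Take a large $n\in I\setminus I'$, so
that $t_n=q_n^{1/8}$, and put
$$\tau=q_n^{1/4},\qquad \delta=\frac1{10\,(3|W|t_nk_n+b)}.$$
Note that $\delta\tau\to\infty$ as $n\to\infty$ in $I\setminus I'$.

Write each label of level $i$, and each element of $\F_i$, as a string of
$k_i$ bits. Since $X^n=(p^{n+1},s^{n+1})$, formulas (\ref{code}) express $X$
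and $Y$ through the bits of the fields
\begin{equation}\label{bits}
\lambda^1,\dots,\lambda^{n+1},\qquad c^1,\dots,c^n,\qquad s^{n+1},\qquad\beta.
\end{equation}
Flip each of these bits with probability $\delta$, independently of each other
and of everything else. Applied to the new bits, the same formulas produce
ancestors $a'_i(v)$ and fields $X'$, $Y'$. We do not claim that $X'$ is
distributed as $X$.

Let us check that $Y'$ is close to $Y$. Write $a_i=a_i(e)$ and $a'_i=a'_i(e)$.
Suppose that no bit is flipped in the variables
$$\lambda^i_{a_i},\ \lambda^i_{a'_i}\ \ (1\le i\le n+1),\qquad
c^i_{a_i}\ \ (1\le i\le n),\qquad s^{n+1}_{a_n}.$$
If $a_{i-1}=a'_{i-1}$, then $a_i$ and $a'_i$ are selected from the same set,
and each of them has the same label before and after the flips. Therefore
$a_i=a'_i$. Thus the two chains of ancestors, and their pointers, coincide up
to level $n+1$. Descending along the chain by (\ref{code}), we get $X'_e=X_e$.

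The number of bits in the listed variables is at most
$$2\sum_{i\le n+1}k_i+\sum_{i\le n}t_ik_i+k_{n+1}\le3t_nk_n.$$
The set of flipped bits is independent of the old labels. It is also
independent of the new labels, because these are independent and uniform for
every fixed set of flips. Hence each of the listed bits is flipped with
probability $\delta$, and $\Pr(X'_e\ne X_e)\le3\delta t_nk_n$. By invariance
and the choice of $\delta$,
$$\Pr(Y'_e\ne Y_e)\le\frac1{10},\qquad \Pr(Y'_e\ne Z_e)\le\frac2{10}.$$

Now adjoin to $Z$ its own labels, masks and fields of higher levels, by taking
the relatively independent joining over $Z$. The resulting joint distribution
is $G$-invariant. In this adjoined system let $f$ be the polynomial of level
$n$ at the $n$-th ancestor of $e$. Since $n\in I$, its lowest $\tau$
coefficients are independent and uniform, so
\begin{equation}\label{atom}
\Pr(f=\varphi)\le q_n^{-\tau}\quad\text{for every polynomial }\varphi.
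\end{equation}
Put $M(y)=\bigcup_{u\in E_n}M^n_u(y)$. By (\ref{sizes}) and Lemma 2.3,
$|M(y)|\le q_n^3$. Applying Lemma 2.3 to $Y$ and to $Y'$, with $Z$ in the role
of $X$, we obtain
\begin{equation}\label{lower}
\Pr\bigl(f\in M(Y)\cap M(Y')\bigr)\ge1-\frac2{10}-\frac3{10}=\frac12.
\end{equation}

It remains to bound this probability from above. The list $M(Y)$ is determined
by $Y$ on $E_nE_n^{-1}$. So it is a function of a fixed finite collection
$\omega$ of the bits (\ref{bits}), in which the shares $s^{n+1}_u$ occur only
for $u\in U=E_nE_n^{-1}WE_n$. For large $n$, by (\ref{sizes}),
$$|U|\le|W|\,q_n^{96/31}\le q_n^4\le t_{n+1}.$$
By (\ref{indep}) and Lemma 2.2(a) at level $n+1$, these shares are
independent, uniform, and independent of the other fields in (\ref{bits}).
Thus $\omega$ consists of independent fair bits. The list $M(Y')$ is the same
function of the new bits $\omega'$, and $(\omega,\omega')$ is the Bernoulli
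joining.

Put $w_\varphi=\Pr(\varphi\in M(Y))$, so that $\sum_\varphi w_\varphi\le
q_n^3$. At most $q_n^{3+\tau/2}$ polynomials satisfy
$w_\varphi>q_n^{-\tau/2}$. By (\ref{atom}), $f$ is one of them with
probability at most $q_n^{3-\tau/2}$. For each of the other polynomials,
(\ref{hyper}) gives
$$\Pr\bigl(\varphi\in M(Y)\cap M(Y')\bigr)\le w_\varphi^{1+\delta}
\le w_\varphi\,q_n^{-\delta\tau/2}.$$
Summing, we find
$$\Pr\bigl(f\in M(Y)\cap M(Y')\bigr)\le q_n^{3-\tau/2}+q_n^{3-\delta\tau/2}.$$
The right-hand side tends to zero along $I\setminus I'$, which contradicts
(\ref{lower}). The last assertion of (ii) follows on taking $I'=\varnothing$.
The theorem is proved.

\vspace{3mm}
In our examples the set $K$ grows with $m$. It is natural to ask (compare
\cite{Ly}): \emph{on a non-amenable group, can an invariant field satisfy
{\rm (i)} with one set $K$ for all $m$ and not be a Bernoulli factor?}

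\section{Completely positive entropy}

For a finite-valued observable $\xi$ of an action $T$ we write
$\xi_v=\xi\circ T_v^{-1}$ and $\xi_\Phi=(\xi_v)_{v\in\Phi}$. Shannon entropy
is denoted by $H$, and
$\eta(\theta)=-\theta\ln\theta-(1-\theta)\ln(1-\theta)$. If two
$\{0,1\}$-valued variables differ with probability at most $\theta\le1/2$,
then the conditional entropy of either, given the other, is at most
$\eta(\theta)$.

\statement{Lemma 3.1}{Let $B$ be a Bernoulli action and let $\xi$ be a
nonconstant $\{0,1\}$-valued observable of $T_I\times B$. There is $c>0$ such
that $H(\xi_\Phi)\ge c|\Phi|$ for all finite $\Phi\subset G$.}

Proof. We may again take for $B$ the shift on $\beta$. Choose $0<\theta<1/4$
with $4\eta(2\theta)\le H(\xi)$. Find a finite set $W$ and a $\{0,1\}$-valued
function $\zeta$ of $X_W,\beta_W$ such that $\Pr(\zeta\ne\xi)\le\theta$. Take
$n$ with $t_n\ge|W|$ and put $R=WR_n$.

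A maximal set $S\subset\Phi$ for which the sets $vR$, $v\in S$, are disjoint
has at least $|\Phi|/|R|^2$ points. Given $X^n$, the variables $\zeta_v$,
$v\in S$, are functions of disjoint groups of independent variables. By
Lemma 2.2(b), the conditional distribution of each of them is that of $\zeta$.
So they are independent, and
$$H(\xi_\Phi)\ge H(\zeta_S)-H(\zeta_S\mid\xi_S)
\ge|S|\bigl(H(\xi)-2\eta(\theta)\bigr)\ge\frac{H(\xi)}{2|R|^2}\,|\Phi|.$$
The lemma is proved.

\vspace{3mm}
The same computation applies to any finite-valued $\xi$ and arbitrarily good
approximations $\zeta$. It shows that $H(\xi_S)\ge(H(\xi)-\eps)|S|$ for all
sufficiently spread out finite sets $S$, which is the property of
\emph{uniform mixing}. In the terminology of \cite{RT}, the lemma says that
$T_I\times B$ has completely positive $P$-entropy for every sequence $P$ of
finite sets.

\statement{Theorem 3.2}{Let $G$ be a countably infinite amenable group and
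$0<h\le\infty$. There is a continuum of free K-actions of $G$ with entropy
$h$, none of which is Bernoulli and none of which is a factor of another.}

Proof. Lemma 3.1, applied to F{\o}lner sets, shows that all products
$T_I\times B$ are K-actions.

Next, the entropy of $T_I$ is small when $q$ is large. Put
$Q_u=(\lambda^1_u,f^1_u)$ if $u\in\pi_1(G)$, and $Q_u=*$ otherwise. The parent
$\pi_1(v)$ can be found by comparing only the points of $vD_1\cap\pi_1(G)$, so
$X$ is an equivariant function of $Q$. With $\rho=3q^{-15/16}$ we get from
(\ref{rare})
$$h(T_I)\le H(Q_e)\le\eta(\rho)+\rho\,(q^{1/4}+65)\ln q.$$
Choose $q$ so that the right-hand side is less than $h$. Let $B_I$ be a
Bernoulli action of entropy $h-h(T_I)$, so that $h(T_I\times B_I)=h$.

Let $I$ run over a continuum of infinite subsets of $\N$ with finite pairwise
intersections. By Theorem 2.1(ii), the actions $T_I\times B_I$ have the
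required properties. The theorem is proved.

\topic{Sofic entropy} A sofic approximation of $G$ is a sequence of finite
sets $V_j$ with permutations $v\mapsto v\cdot g$, $g\in G$, subject to the
following condition. For fixed $g,g'$, all but $o(|V_j|)$ points satisfy
$(v\cdot g)\cdot g'=v\cdot(gg')$ and, if $g\ne g'$, also
$v\cdot g\ne v\cdot g'$.

Let $\alpha$ be an observable with values in a finite set $A$, and let
$\Phi\subset G$ be finite. A configuration $x\in A^{V_j}$ is a
\emph{$(\Phi,\eps)$-model} of $\alpha$ if, for uniformly chosen $v\in V_j$,
the distribution of $(x_{v\cdot g})_{g\in\Phi}$ is within $\eps$ of that of
$\alpha_\Phi$ in total variation. If $\xi=\kappa\circ\alpha$, let
$N_j(\xi,\alpha,\Phi,\eps)$ be the number of different configurations
$\kappa\circ x$ obtained from such models. The sofic entropy of the action is
(see \cite{Ke1}, \cite{Bow})
$$\sup_\xi\ \inf_{\alpha,\Phi,\eps}\ \limsup_j\
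\frac{\ln N_j(\xi,\alpha,\Phi,\eps)}{|V_j|},$$
where $\xi$ and $\alpha$ are finite-valued and $\xi$ is a function of
$\alpha$.

\statement{Theorem 3.3}{Let $G$ be a countably infinite sofic group. Every
nontrivial factor of $T_I\times B$, where $B$ is a Bernoulli action, has
positive entropy with respect to every sofic approximation. Thus $G$ has a
continuum of free K-actions, none of which is a factor of a Bernoulli action
or of another one.}

Proof. As in \cite{Ke2} and \cite{AB}, we transfer independence on a spread
out set to the models. Let $\xi$ be a nonconstant $\{0,1\}$-valued observable
of the factor. Choose $\theta,\zeta,n,R$ as in Lemma 3.1. Let $\alpha$,
$\kappa$, $\Phi\ni e$ and $\eps$ be given, with $\xi=\kappa\circ\alpha$. Find
a function $\alpha'$ of finitely many coordinates of $(X,\beta)$ such that
$$\Pr(\alpha'\ne\alpha)\le\min\bigl(\theta,\ \eps/(2|\Phi|)\bigr).$$
By Lemma 2.2(b), for some $m>n$ the joint distribution of $\zeta$ and
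$\alpha'_\Phi$ does not change when $X^m$ is replaced by a constant field.

Carry out the construction on $V_j$. That is, place independent variables
$\beta_v,\lambda^i_v,c^i_v$, $i\le m$, at the points $v\in V_j$, take $X^m$
constant, and read $v\cdot g$ for $vg$ in all the formulas. The functions
$\alpha'$ and $\zeta$ give random configurations $x\in A^{V_j}$ and
$z\in\{0,1\}^{V_j}$. Only finitely many elements of $G$ are involved. Hence,
for all but $o(|V_j|)$ points $v$, we have $v\cdot e=v$ and the computation of
$z_v$ and $(x_{v\cdot g})_{g\in\Phi}$ is an exact copy of the computation of
$\zeta$ and $\alpha'_\Phi$ on $G$. Call these points regular.

Each pattern $(x_{v\cdot g})_{g\in\Phi}$ is independent of all but a bounded
number of the others. By Chebyshev's inequality, with probability tending to
$1$ the configuration $x$ is a $(\Phi,\eps/2)$-model of $\alpha'$, and hence a
$(\Phi,\eps)$-model of $\alpha$. It follows that
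$$H(\kappa\circ x)\le\ln N_j(\xi,\alpha,\Phi,\eps)+o(|V_j|).$$

For large $j$ there is a set $S$ of at least $|V_j|/(2|R|^2)$ regular points
for which the sets $v\cdot R$ are disjoint. Conditioning on $X^n$, as in
Lemma 3.1, we see that the $z_v$, $v\in S$, are independent copies of $\zeta$.
Also $\Pr(\kappa(x_v)\ne z_v)\le2\theta$ for $v\in S$. Therefore
$$H(\kappa\circ x)\ge|S|\bigl(H(\zeta)-\eta(2\theta)\bigr)
\ge|S|\bigl(H(\xi)-2\eta(2\theta)\bigr)\ge\frac{H(\xi)}{4|R|^2}\,|V_j|.$$
The set $R$ does not depend on $\alpha,\Phi,\eps$, so the entropy of the
factor is positive. The last assertion follows from Theorem 2.1(ii), with the
same family of sets $I$ as in Theorem 3.2. The theorem is proved.

\section{A Pinsker factor without an independent complement}

Let $G$ be a countably infinite amenable group. The \emph{Pinsker factor} of
an action is its largest factor of zero entropy. An \emph{independent
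complement} of a factor is a factor that is independent of it and generates
the whole system together with it. We obtain the required example by choosing
the parents in the construction of Section 2 deterministically.

\topic{Labels of zero entropy} The group $G$ has a free weakly mixing action
of zero entropy, since each of these three properties is generic (see
\cite{GK}, \cite{KP} and \cite{Bow0}, respectively). By the theorem of
M.~Ab\'ert and B.~Weiss \cite{AW}, a free action weakly contains all Bernoulli
actions. In particular, it has an observable whose shifts by a given finite
set are, up to an arbitrarily small error in total variation, independent and
uniform on a given finite alphabet.

The event $e\in\pi_n(G)$ depends only on the labels in $D_n^{-1}D_n$, and for
independent labels we proved (\ref{rare}) with the constant $2$. So for each
$n$ there is an invariant weakly mixing field $\lambda^n$ of zero entropy,
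with values in $\{0,\dots,q_n-1\}$, that satisfies (\ref{rare}). Take these
fields independent of each other and of the masks. The shift on
$\Lambda=(\lambda^1,\lambda^2,\dots)$ is weakly mixing and has zero entropy.

With these labels and $I=\varnothing$, construct the fields $X^n$ as before.
Relations (\ref{code}) and (\ref{indep}) still hold. So do Lemmas 2.2 and 2.3:
the first concerns fixed labels, and the second uses only invariance and
(\ref{rare}). Let $T$ be the shift on the pair $(X,\Lambda)$.

\statement{Theorem 4.1}{The action $T$ is ergodic, and its Pinsker factor has
no independent complement. Consequently every countably infinite amenable
group has an ergodic action that is not the direct product of a K-action and
an action of zero entropy.}

Proof. Let $\xi$ be a $\{0,1\}$-valued observable that is not a function of
$\Lambda$. Choose $0<\theta<1/2$ with $4\eta(\theta)\le H(\xi\mid\Lambda)$,
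and a $\{0,1\}$-valued function $\zeta$ of $\Lambda$ and $X_W$, with $W$
finite, such that $\Pr(\zeta\ne\xi)\le\theta$. Define $n$, $R$ and
$S\subset\Phi$ as in Lemma 3.1. Given $\Lambda$ and $X^n$, the variables
$\zeta_v$, $v\in S$, depend on disjoint groups of masks. By Lemma 2.2(b) their
conditional distributions do not depend on $X^n$. So they are independent
given $\Lambda$, and
$$H(\xi_\Phi\mid\Lambda)\ge|S|\bigl(H(\xi\mid\Lambda)-2\eta(\theta)\bigr)
\ge\frac{H(\xi\mid\Lambda)}{2|R|^2}\,|\Phi|.$$
Hence the Pinsker factor is generated by $\Lambda$. It contains all invariant
sets and is ergodic, so $T$ is ergodic.

Suppose that $\mathcal K$ is an independent complement of this factor. For
some $n\ge1$ there is an $A_0$-valued variable $Y_e$, measurable with respect
to $\mathcal K$ and $\lambda^1,\dots,\lambda^n$, such that
$\Pr(Y_e\ne X_e)\le1/10$. The field $Y$ formed by its shifts is independent of
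$\lambda^{n+1}$. Consider the set
$$C(Y)=\bigl\{u\,g_{n+1}(p):\ u\in E_n,\ (p,s)\in L^n_u(Y)
\text{ for some }s\bigr\}.$$
It has at most $q_n^3$ points. By Lemma 2.3, with probability at least $4/5$
the symbol $X^n_{a_n(e)}$ belongs to $L^n_{a_n(e)}(Y)$. In that case $C(Y)$
contains the point $a_{n+1}(e)\in\pi_{n+1}(G)$. But the set $\pi_{n+1}(G)$ is
independent of $Y$, so (\ref{rare}) gives
$$\frac45\le\Pr\bigl(C(Y)\cap\pi_{n+1}(G)\ne\varnothing\bigr)
\le3q_n^3\,q_{n+1}^{-15/16}=3q_n^{-27},$$
a contradiction.

Finally, suppose that $T$ is the product of a K-action and an action of zero
entropy. The second factor lies in the Pinsker factor. The first is
independent of the Pinsker factor, because K-actions are disjoint from actions
of zero entropy (\cite{GTW}; see also \cite[Theorem 4.1]{RT}). So the first
factor is an independent complement, which is impossible. The theorem is
proved.

\end{document}
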